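# Embedded constant mean curvature ends in ℍ² × ℝ above the critical value

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every properly embedded annular end of constant mean curvature $h>\frac12$ in $\mathbb H^2\times\mathbb R$ converges exponentially to a periodic surface of an explicit two parameter family, whose axis may be vertical, horizontal or tilted. We also prove that these are the only properly embedded $h$-surfaces with finite genus and two ends. The proofs use a Jacobi function built from the Abresch–Rosenberg differential and an index count for a pencil of one-forms.

## Introduction

Embedded ends of nonzero constant mean curvature (*cmc*) in $\mathbb R^3$ have been understood since the late 1980s. Meeks [Me] showed that a properly embedded annular end stays in a solid cylinder. Korevaar, Kusner and Solomon [KKS] then proved that it converges exponentially to a Delaunay unduloid, and that unduloids are the only properly embedded cmc surfaces with finite genus and two ends. The same holds in $\mathbb H^3$ for mean curvature greater than one [KKMS].

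In $\mathbb H^2\times\mathbb R$ the picture depends on how the mean curvature $h$ compares with $\frac12$. For $0<h\le\frac12$ ends are flexible: non rotational ones were built as exterior graphs by Elbert, Nelli and Sa Earp [ENS] for $h=\frac12$, and by Citti and Senni [CS] for $h<\frac12$. For $h>\frac12$ there are rotational spheres and unduloids [HH], and one expects Euclidean rigidity. Espinar, Gálvez and Rosenberg [EGR] excluded surfaces with finite topology and one end. Mazet [Ma], building on [HLR], treated ends and surfaces that are assumed to lie in a vertical cylinder. This assumption fails for the tilted cylinders of Onnis [O] and for the horizontal unduloids of Manzano and Torralbo [MT]. It also fails for the tilted unduloids whose existence problem was studied by Vržina [V].

Here we prove both theorems of [KKS] for every $h>\frac12$, with no assumption on the position of the surface. Theorem 2 says that every properly embedded annular end converges exponentially to an unduloid. Theorem 3 says that a properly embedded surface with finite genus and two ends is an unduloid.

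The Euclidean proofs use reflections in all the planes parallel to the axis. A tilted geodesic of $\mathbb H^2\times\mathbb R$ lies in only one mirror plane, so two substitutes are needed.

- For the ends we use a Jacobi function which is odd with respect to that plane. Its role is the one played by Shiffman's function for minimal surfaces [S, H, MPR].
- To exclude positive genus we construct a pencil of one-forms whose zeros have negative index, in the spirit of Hopf's method as extended in [GM]. We combine it with a horizontal counterpart of the maximum principle used in [AEG] for vertical graphs.

The linking argument and the general plan of the a-priori estimates come from [Me] and [KKS].

Section one contains the notation and the model surfaces. Section two contains the estimates on an end and the study of surfaces with a mirror plane. The two main theorems are proved in section three.

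## 1. Hyperbolic setting

Throughout, $M=\mathbb H^2\times\mathbb R$, $h>\frac12$, $\mu=\frac1{2h}$ and $\varepsilon^2=4h^2-1$. The letters $C,\delta$ denote positive constants which may change from line to line. An *$h$-end* is a properly embedded $h$-surface diffeomorphic to $S^1\times[0,\infty)$. It is *confined* if its projection to $\mathbb H^2$ is bounded.

An oriented geodesic of $\mathbb H^2$ gives coordinates $(s,\rho,t)\in\mathbb R^3$ on $M$, taken positively oriented, with metric
$$\cosh^2\!\rho\,ds^2+d\rho^2+dt^2 .$$
We put $P=\{\rho=0\}$ and call *translations* the isometries which add constants to $s$ and $t$. The fields
$$K_\pm=e^{\pm s}(\partial_\rho\mp\tanh\rho\,\partial_s)$$
are parabolic Killing fields.

On an $h$-surface, $N$ is the unit normal in the direction of the mean curvature vector, $S$ is the shape operator, $J=N\times$, and $\partial_t=T+\nu N$ with $T$ tangent. Then
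$$\nabla T=\nu S,\qquad \nabla\nu=-ST,\qquad K_{\rm Gauss}=\det S-\nu^2,\qquad \operatorname{div}S=-\nu T.\tag{1}$$
Conversely, on a simply connected surface, data satisfying (1), $|T|^2+\nu^2=1$ and $\operatorname{tr}S=2h$ come from an $h$-immersion. It is unique up to isometries preserving the orientation of both factors [D].

We set
$$f=\sinh\rho,\qquad \phi=\cosh\rho\,\langle N,\partial_\rho\rangle,\qquad u_\pm=\langle N,K_\pm\rangle .$$
The ambient Hessian of $f$ is $f$ times the metric of $\mathbb H^2$. Hence
$$\nabla^2f=f(\mathrm{Id}-T\otimes T)+\phi S,\qquad \nabla\phi=-S\nabla f-\nu fT,\qquad\langle\nabla f,T\rangle=-\nu\phi.\tag{2}$$

A *Jacobi function* is a solution of $\Delta w+(|S|^2-|T|^2)w=0$. Normal components of Killing fields are examples. Let $\Gamma$ be a cycle in the surface, with conormal $\eta$, and let $\Delta$ be a 2-chain of $M$ spanning it, with coherent normal $n$. The Wronskian of two Jacobi functions and the flux of a Killing field are
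$$\mathcal W(w,w')=\int_\Gamma(w\,\partial_\eta w'-w'\partial_\eta w),\qquad F(K)=\int_\Gamma\langle K,\eta\rangle-2h\int_\Delta\langle K,n\rangle .$$
Both depend only on the homology class of $\Gamma$.

We use the following known results.

- **(F1)** There is an embedded rotational $h$-sphere [HH]. We fix $\varrho$ such that it lies in the open ball of radius $\varrho$ about its centre.
- **(F2)** There is $C_0=C_0(h)$ such that a compact embedded $h$-surface with boundary in a horizontal or vertical totally geodesic plane lies within distance $C_0$ of that plane. See [AEG], and [EGR, Theorem 6.2] with its extension to $h>\frac12$ stated there.
- **(F3)** For a confined $h$-end there is a rotational unduloid such that every divergent sequence of vertical translates of the end that does not escape to infinity subconverges smoothly to a vertical translate of that unduloid. A noncompact properly embedded $h$-surface of finite topology in a vertical cylinder is a rotational unduloid [Ma]. Here and below, cylinders count as unduloids.
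- **(F4)** The properly embedded minimal surfaces of genus zero in $\mathbb R^3$ are the plane, the catenoid, the helicoid and Riemann's examples [MPR]. Only the first two have quadratic area growth.

### 1.1 The Abresch–Rosenberg differential

Let $A=S+\mu\,T\otimes T$. Given the first two equations in (1), the last one says that the traceless part $A_0$ of $A$ is divergence free. Equivalently, $Q=A(\partial_z,\partial_z)dz^2$ is holomorphic [AR].

For a conformal parameter $z=x+iy$ we write the metric as $R^2|dz|^2$, and we put $e_1=\partial_x/R$, $e_2=\partial_y/R$ and $T=ae_1+be_2$. Suppose that $Q=-\frac k{4\mu}dz^2$ with $k$ a real constant. Then
$$S=\frac1R\begin{pmatrix}p&0\\0&q\end{pmatrix}+\mu\,JT\otimes JT,\qquad q-p=\frac k{\mu R},\qquad q+p=\mu R(\varepsilon^2+\nu^2).\tag{3}$$
Define $U$ and $V$ by
$$U\,dx+V\,dy=d\log R-\mu\nu\,dt .$$

**Proposition 1.** *In this situation $V$ is a Jacobi function, and*
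$$\begin{aligned}
a_x&=\nu p-Vb,& a_y&=Ub,\\
b_x&=Va,& b_y&=\nu q-Ua,\\
\nu_x&=-ap,&\nu_y&=-bq,\\
U_x&=-pq-V_y,\qquad& U_y&=kab+V_x,\\
p_x&=Uq+k\nu a,& p_y&=Vq,\\
q_x&=Up,& q_y&=Vp-k\nu b.
\end{aligned}\tag{4}$$

*Proof.* The first three lines are the first two equations of (1), written in the frame $e_1,e_2$. The last two lines follow by differentiating the expressions for $q\pm p$. The Gauss equation gives
$$U_x+V_y=-R^2(\det S-\mu\langle ST,T\rangle)=-pq,$$
and by definition $U_y-V_x=\mu(\nu_xt_y-\nu_yt_x)=kab$.

Eliminating $U$ from the fourth line, we get
$$V_{xx}+V_{yy}=-(kab)_x-(pq)_y=-\big(p^2+q^2+k(a^2-b^2)\big)V .$$
By (3), the last bracket equals $R^2(|S|^2-|T|^2)$. ∎

### 1.2 The $\mathcal D_{r,\theta}$ family

For $k=1$ and $V=0$, system (4) reads $\Phi_x=\mathcal X(\Phi)$, $\Phi_y=\mathcal Y(\Phi)$, where $\Phi=(a,b,\nu,U,p,q)$. Substitution shows that the polynomial fields $\mathcal X,\mathcal Y$ commute and are tangent to
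$$\mathcal M=\{a^2+b^2+\nu^2=1,\quad q^2-p^2=\varepsilon^2+\nu^2,\quad q>0\}.$$
It also shows that they preserve
$$I_1=U^2+q^2+b^2,\qquad I_2=aq+\nu U .$$
The levels of $I_1$ in $\mathcal M$ are compact, so solutions are defined on all of $\mathbb C$.

Given a solution, define $R$ and $S$ by (3). Then $d\log R=U\,dx+\mu\nu R(a\,dx+b\,dy)$, and the preceding proof, read backwards, gives (1). So each orbit in $\mathcal M$ defines a complete $h$-surface, which we call an *unduloid*.

Changing the sign of $(a,b,\nu)$ gives a congruent surface, and $I_2^2\le I_1$. We may therefore write $I_1=r^2$ and $I_2=r\cos\theta$, with $\theta\in[0,\frac\pi2]$.

**Proposition 2.** *There is exactly one orbit, and so one unduloid $\mathcal D_{r,\theta}$, for each pair with*
$$r^2\ge r_0(\theta)^2=\frac{4h^2(4h^2-1)}{4h^2-\sin^2\theta},$$
*and there are no others. Moreover:*

1. *$\mathcal D_{r,\theta}$ is a properly embedded annulus, invariant under a nontrivial translation. It is rotational exactly when $\theta=0$, that is, when $b\equiv0$.*
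2. *If $\Lambda=r\sin\theta>0$, then in suitable coordinates it is symmetric with respect to $P$, and*
$$\Lambda f=Rb,\qquad\Lambda\phi=-b\,(q+\mu R|T|^2).\tag{5}$$
3. *Every slope occurs as the direction of the translation for some $r>r_0(\theta)$.*

*Proof.* The function $b$ depends only on $y$, and
$$b_{yy}=-(U^2+q^2+1-b^2)\,b,\qquad q\ge\varepsilon .$$
So $b$ oscillates or vanishes identically. At its zeros $b_y^2=I_1-I_2^2=\Lambda^2$. Hence each orbit contains a point with $b=0$ and $b_y=\Lambda$. Such points are given by
$$(q,U)=r(\cos\psi,-\sin\psi),\qquad(a,\nu)=\big(\cos(\psi-\theta),-\sin(\psi-\theta)\big),\qquad|\psi|<\tfrac\pi2,$$
$$p^2=r^2\cos^2\psi-\varepsilon^2-\sin^2(\psi-\theta),\tag{6}$$
and on them $\psi_x=p$. This is a pendulum. The set (6) is empty for $r<r_0$, an equilibrium for $r=r_0$, and one closed trajectory for $r>r_0$. Thus each nonempty level of $(I_1,I_2)$ is a single compact orbit, and $\Phi$ is periodic in $x$.

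If $\theta=0$, then $b\equiv0$ and $\Phi$ does not depend on $y$. The $y$-curves are horizontal, with curvature $(r+\mu Ra)/R$. By (3), $(r+\mu Ra)^2=R^2+r^2+1$, so they are circles. Since $t_x=Ra>0$, we obtain an embedded rotational unduloid.

Let $\theta>0$. For a vector field with components $c$ in the frame $(e_1,e_2,N)$, the ambient connection is
$$\bar\nabla_xc=c_x-(pe_2+\mu Rb\,\partial_t)\times c,\qquad\bar\nabla_yc=c_y+(qe_1+UN+\mu Ra\,\partial_t)\times c .$$
Consider the horizontal field
$$n=\partial_t\times(qe_1+UN)-\mu Rb\,(N-\nu\partial_t).$$
Let $X'$ be the projection of the immersion to the hyperboloid $\mathbb H^2\subset\mathbb R^{2,1}$. Using (3) and (4) we find
$$d(Rb)=\langle n,dX'\rangle,\qquad \bar\nabla n=Rb\,dX' .$$
Hence $n-Rb\,X'$ is a constant vector of $\mathbb R^{2,1}$. Evaluating where $b=0$ shows that it is spacelike of length $\Lambda$. Taking $P$ orthogonal to it gives (5).

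Let $y=0$ and $y=y_1$ be consecutive zeros of $b$. By (5) the surface meets $P$ orthogonally along these lines. By the reflection principle it is symmetric across both, so the immersion has period $2y_1$ in $y$. The period in $x$ induces an isometry which fixes the constant vector, and so it is a translation.

The two lines are mapped to curves $c_0,c_1\subset P$ with velocity $R(\pm\nu,a)$. Along each of them $b_y$ and $I_2$ are constant, and $\nu b_y+aI_2=q>0$. So each curve is a graph over a straight line, and the translation is nontrivial.

By (5), the map $(s,t)$ is a local diffeomorphism on $0<y<y_1$, and it is proper on the closed strip. Let $\chi_j$ be the indicator function of the left side of $c_j$. By degree theory, a point off the two curves has $\pm(\chi_0-\chi_1)$ preimages, with a fixed sign. Since the map is open, it is injective on the open strip and its image avoids both curves. The image of the middle line then separates $c_0$ from $c_1$. So the surface is an embedded bigraph.

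The translation vector is $\int R(\pm\nu,a)\,dx$ over a period of (6), and it is continuous for $r>r_0$. By the symmetry $\psi\mapsto-\psi$, it is vertical for $\theta=0$ and horizontal for $\theta=\frac\pi2$. This proves the last item. ∎

## 2. Geometry of $h$-surfaces in $\mathbb H^2\times\mathbb R$

We first locate an end and bound its geometry. We then study the class of surfaces which contains its limits at infinity.

### 2.1 The position of an end

The first result is the linking argument of [Me].

**Proposition 3.** *Let $E$ be an $h$-end, and let $\mathcal T$ be a compact solid torus containing the $\varrho$-neighbourhood of its core. A closed curve in $E\setminus\mathcal T$ which is null-homologous in $E$ does not link the core.*

*Proof.* We may assume transversality. The curve bounds a 2-chain in $E$. Its multiplicity is constant on each component of $E\cap\mathcal T$, and zero on those which meet $\partial E$. If the linking number is not zero, some component $\Delta$ that misses $\partial E$ has nonzero intersection number with the core.

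Loops in $\Delta$ can be pushed off $\Delta$, so they are trivial in $\pi_1(\mathcal T)$. Thus $\Delta$ lifts to a compact surface separating the two ends of the universal cover of $\mathcal T$. Slide an $h$-sphere along the lifted core, starting on the side to which $N$ points. At the first contact the maximum principle shows that $E$ contains the sphere, which is absurd. ∎

The coordinate map $M\to\mathbb R^3$ does not increase distances, so we may use Euclidean tori in the coordinates $(s,\rho,t)$. We identify a half-plane $\Pi\subset\mathbb H^2$ with $\Pi\times\mathbb R$.

**Proposition 4.** *Let $E$ be an $h$-end which is not confined.*

1. *Its projection has exactly one ideal point $\xi$. If $\xi\notin\partial_\infty\Pi$, all components of $E\cap\Pi$ are compact.*
2. *Use any geodesic ending at $\xi$ to define the coordinates, and reverse $t$ if necessary. Then $\rho$ is bounded on $E$, and $s,t$ are bounded below.*
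3. *There is $L$ such that no $o,o'\in E$ satisfy*
$$s(o)-s(o')>L\qquad\text{and}\qquad t(o')-t(o)>L.\tag{7}$$

*Proof.* Let $\zeta$ be one of $\pm s,\pm t$, in any coordinate system. We claim that $\{\zeta\le c\}$ and $\{\zeta\ge c+2\varrho+2\}$ cannot both contain proper rays of $E$.

Otherwise, join the rays to form a proper line. It meets the intermediate slab in a compact set. Surround this set by a large round solid torus lying in the slab. Close up the line by an arc in a sub-end which misses a Euclidean ball containing the torus. By letting this arc wind around the sub-end we make the loop null-homologous in $E$. It links the core once, against Proposition 3.

Suppose that $\zeta$ is unbounded above. By (F2), each set $E\cap\{\zeta\ge c\}$ has a noncompact component. By the claim, all components of all the sets $E\cap\{\zeta\le c\}$ are compact. Then (F2) shows that $\zeta$ is bounded below. It also gives the following.

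> (∗) Every $o\in E$ is joined in $E$ to $\partial E$ within $\{\zeta\le\zeta(o)+C\}$, and to infinity within $\{\zeta\ge\zeta(o)-C\}$.

Statement (∗) is trivially true when $\zeta$ is bounded.

If there were two ideal points, then $s$ would be unbounded in both directions for the geodesic joining them. If $\xi\notin\partial_\infty\Pi$, then $\Pi=\{s\le c\}$ for the geodesic orthogonal to $\partial\Pi$ which ends at $\xi$. This proves item 1.

By (F2), the projection of $E$ lies within distance $C_0$ of the convex hull of $\xi$ and the projection of $\partial E$. Also, $t$ cannot be unbounded in both directions. This proves item 2.

Suppose that (7) holds with $L$ very large. Let $c$ be the midpoint of $o,o'$ in the $(s,t)$-plane. By item 2, $\partial E$ lies far below $c$ and far to its left. By (∗) there is a path in $E$ from $\partial E$ to $o$ passing far below $c$, which continues to infinity far to the right of $c$. There is also a path from $\partial E$ to $o'$ far to the left of $c$, which continues to infinity far above $c$.

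Join the two paths along $\partial E$, and in a sub-end where $s+t$ is very large, so as to get a null-homologous loop. Its projection winds once around $c$ and stays far from $c$. Take a long rectangle with two sides parallel to the $\rho$-axis, one through $c$ and one through a point where $s$ and $t$ are very negative. The loop links this rectangle and avoids its $\varrho$-neighbourhood. This contradicts Proposition 3. ∎

**Proposition 5.** *In the same situation there is a compact set $\mathcal K\subset\mathbb H^2$ with the following property. If a closed half-plane $\Pi$, with inner normal $n$, misses $\mathcal K$ and $\xi\notin\partial_\infty\Pi$, then $\langle N,n\rangle\le0$ on $E\cap\partial\Pi$.*

*Proof.* Let $B$ be a ball transverse to $E$ which contains $\partial E$. Let $\mathcal K$ be the closed $(C_0+1)$-neighbourhood of its projection. Push $\Pi$ into itself along a geodesic orthogonal to its boundary, obtaining half-planes $\Pi_c$ for $c\ge0$.

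The set $E\cap\Pi$ has bounded projection, and by (F2) the set $E\cap\Pi_c$ lies within distance $C_0$ of $\partial\Pi_c$. So the mirror images of the sets $E\cap\Pi_c$ project to a bounded set which avoids the projection of $B$. Choose a half-plane $\Pi^*$, transverse to $E$ and with $\xi\notin\partial_\infty\Pi^*$, whose interior contains these images, $\Pi$ and $B$.

Each component of $E\cap(\Pi^*\setminus\operatorname{int}B)$ is compact and cuts off a bounded region $W$ of the simply connected manifold $\Pi^*\setminus\operatorname{int}B$. Over $\Pi$, the projection of $W$ is contained in that of $E$. So the mirror images of $W\cap\Pi_c$ never reach $\partial B$ or $\partial\Pi^*$.

Apply Alexandrov reflection to $W$, with $c$ decreasing from $+\infty$. A first contact at $c>0$ would produce a closed surface inside $E$. Hence the process reaches $c=0$, which gives the inequality. ∎

### 2.2 A-priori estimates

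**Theorem 1.** *Let $E$ be as in Proposition 4, and put $\ell=s+t$. Then $E$ has a conformal parametrization $X$ on $[0,\infty)\times\mathbb R/2\pi\mathbb Z$ in which $\log R$ and $S$ are bounded with all their derivatives. For $x\le x'$,*
$$s(x',\cdot)\ge s(x,\cdot)-C,\qquad\ell(x',\cdot)-\ell(x,\cdot)\ge\delta(x'-x)-C.\tag{8}$$

*Proof.* By Proposition 4, $\ell$ is proper, and a subset of $E$ on which $\ell$ has bounded oscillation has bounded diameter.

*Area estimates.* Outside a compact set, $E$ is the boundary of an open set. So, for a vector field $Y$ with compact support far out,
$$\Big|\int_E\operatorname{div}_EY\Big|=2h\Big|\int_E\langle Y,N\rangle\Big|\le2h\int_M|\operatorname{div}Y|.\tag{9}$$
When only $E\cap\operatorname{supp}Y$ has bounded diameter, we first cut off $Y$ away from this set.

Fix $o\in E$ far out, and choose $o^+\in E$ with $\ell(o^+)=\ell(o)+4L+12$. One of the coordinates $s,t$, call it $\zeta$, increases by at least $2L+6$ from $o$ to $o^+$. Put $c=\zeta(o)+L+3$. By item 3 of Proposition 4, on $E$ we have
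$$\zeta\ge c-2\ \Rightarrow\ \ell\ge\ell(o),\qquad\zeta\le c+2\ \Rightarrow\ \ell\le\ell(o^+).$$
So $E$ meets the slab $|\zeta-c|\le2$ in a set of bounded diameter.

Each regular level of $\zeta$ in this slab is homologous to $0$ or to $\pm\partial E$, and it bounds a planar region of bounded area. The Killing field $\partial_\zeta$ is normal to the plane of the level. The flux formula therefore bounds the integral of $|\nabla\zeta|$ on the level. By the coarea formula, $\int|\nabla\zeta|^2\le C$ over the slab.

Next apply (9) to $\chi(\zeta)^2\rho\,\partial_\rho$, where $\chi$ is a cutoff. Since $\operatorname{div}_E(\rho\,\partial_\rho)\ge|\nabla\rho|^2$, the Cauchy–Schwarz inequality gives $\int\chi^2|\nabla\rho|^2\le C$. As $|\nabla\rho|^2+|\nabla\zeta|^2$ is bounded below, the area of $E\cap\{|\zeta-c|\le1\}$ is bounded.

There is an analogous slab before $o$. The product of two one-sided cutoffs gives a function $\chi$ which equals $1$ on the unit ball about $o$. Its support in $E$ has bounded diameter, and its gradient is supported in the two slabs of bounded area. Apply (9) to $\chi\bar\nabla(\operatorname{dist}_o^2/2)$. The Hessian of $\operatorname{dist}_o^2/2$ is at least the metric, so the area of $E$ in the unit ball about $o$ is bounded independently of $o$.

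*Curvature estimates.* Suppose that $|S|$ is unbounded, and rescale at points of almost maximal curvature. By the area bound and the monotonicity formula, we obtain a nonflat properly embedded minimal surface of $\mathbb R^3$ with quadratic area growth. The sheets converging to it are ordered, so its compact subdomains lift to $E$. Hence it has genus zero, and it is a catenoid by (F4). Its waist lifts to simple closed curves $\gamma_n\subset E$, with lengths $l_n\to0$.

At a point of $M$, let $K_1,K_2,K_3$ be the infinitesimal translations along an orthonormal frame with $K_3=\partial_t$. Let $K_0$ be the rotation about the vertical line through the point. The number
$$F(K_1)^2+F(K_2)^2+F(K_3)^2-F(K_0)^2$$
does not depend on the point or the frame, by the invariance of the Killing form of $\mathfrak{sl}_2(\mathbb R)$. So it takes at most two values on simple closed curves of $E$. Computed for $\gamma_n$ at a point of $\gamma_n$, it equals $(1+o(1))\,l_n^2$. This is a contradiction.

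*The conformal factor.* The area of $E\cap\{\ell\le c\}$ grows linearly. So $E$ is parabolic, and it is conformally a half-cylinder.

Consider the component through $o$ of $E\cap\{|\ell-\ell(o)|\le L'\}$. By the preceding estimates it has bounded intrinsic diameter in $E$. For large fixed $L'$ it contains an essential loop. Otherwise it would lie in a disc bounded by a curve in one of the levels $\ell=\ell(o)\pm L'$, and (F2) would bound the oscillation of $\ell$ on that disc independently of $L'$. Thus an essential loop of bounded length passes through each point.

The function $z$ lifts to a univalent function on each intrinsic disc of a fixed small radius. Its image contains no vertical segment of length $2\pi$. Koebe's theorems give $|\nabla x|\le C$ and $|\nabla\log|\nabla x||\le C$. Since $\int|dy|\ge2\pi$ on an essential loop, we also have $|\nabla x|\ge\delta$. So $\log R$ is bounded, and elliptic estimates bound all derivatives.

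Finally, apply (F2) to the annulus $0\le x\le x'$. As $s$ and $t$ are bounded below, we get the first inequality in (8), and the same inequality for $t$. The second inequality follows from these and the area bound. ∎

### 2.3 $P$-admissibility

**Definition.** A complete connected immersed $h$-surface is *$P$-admissible* if $|S|$ and $\rho$ are bounded on it, and $\rho\,u_\pm\le0$.

**Proposition 6.** *A $P$-admissible surface meets $P$, and it does so orthogonally. The functions $u_\pm/f$ are analytic and negative.*

*Proof.* We have $u_\pm\not\equiv0$, because $\rho$ is unbounded on the orbits of $K_\pm$. A nonzero Jacobi function takes both signs near each of its zeros. So $\rho=0$ at the zeros of $u_\pm$.

Conversely, suppose that $\rho=0$ and, say, $u_\pm<0$ at some point. Then $f$ has a local minimum there, with $\phi=-1$. This contradicts
$$\Delta f=(1+\nu^2)f+2h\phi .$$
So the zero sets agree, the intersection with $P$ is orthogonal, and Hopf's lemma gives $u_\pm/f<0$.

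If the surface missed $P$, say $\rho>0$, then $\phi<0$. Omori's maximum principle gives points with $\nabla f\to0$ and $\liminf\Delta f\ge0$. At these points $\Delta f=\sinh\rho-2h\cosh\rho+o(1)$, a contradiction. ∎

**Proposition 7.** *Let $X:\mathbb C/2\pi i\mathbb Z\to M$ be a $P$-admissible conformal immersion with $\log R$ bounded and without transversal self-intersections. Assume that some linear function $\ell(s,t)$ tends to $\pm\infty$ as $x\to\pm\infty$. Then:*

1. *$Q=-\frac k{4\mu}dz^2$ with $k>0$, the function $V$ vanishes, and $X$ covers an unduloid symmetric with respect to $P$. The set $\{\rho=0\}$ consists of lines $y=\text{const}$.*
2. *If the unduloid is not rotational, then $u_+$ and $u_-$ are not proportional, and every bounded Jacobi function vanishing on $\{\rho=0\}$ is zero.*

*Proof.* The differential $Q$ is bounded, so it is a constant multiple of $dz^2$. If it vanished, (3) and (4) would give $p=q$, with $\log p$ bounded, and
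$$(\log p)_{xx}+(\log p)_{yy}=-p^2\le-\delta .$$
Averaging in $y$ gives a contradiction.

The curves $\rho=0$ are tangent to eigendirections of $A$, so they are straight lines in $\mathbb C$. By the reflection principle, $X$ intertwines the reflection in such a line with the reflection in $P$. The latter preserves $\ell$. So the lines are of the form $y=\text{const}$, and $k$ is real. By symmetry, $V=0$ on them.

We now use the Liouville argument of [BCN]. Let $w$ be a bounded Jacobi function vanishing on these lines. Then $w/u_\pm$ is smooth and $\operatorname{div}(u_\pm^2\nabla(w/u_\pm))=0$. For a cutoff $\chi(x)$ this gives
$$\int\chi^2u_\pm^2\,|\nabla(w/u_\pm)|^2\le4\int w^2|\nabla\chi|^2 ,$$
and the right side can be made arbitrarily small. So $w$ is a multiple of $u_+$ and also a multiple of $u_-$.

If $u_+$ and $u_-$ are not proportional, then $w=0$, and in particular $V=0$. If $u_+=cu_-$, the horizontal Killing field $K_+-cK_-$ is tangent to the surface. Its flow consists of conformal automorphisms of the cylinder, so it is constant in the parameter $z$. It is normal to $P$ along $\rho=0$, so it is a multiple of $\partial_y$. Then $R_y=t_y=0$, which gives $V=0$ and $b=0$.

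It remains to exclude $k<0$. In that case $p\ge\delta$ by (3). Along a line $\rho=0$ we have $b=0$, and the vectors $(a,\nu)$ and $(q,U)$ rotate with angular speed $p$. After one turn, $p$ and $R$ also return to their values, by (3). So the image curve in $P$ has positive curvature, and it is invariant under a translation over which its tangent makes one turn. The translation is nontrivial because $\ell$ is unbounded.

Such a curve crosses itself transversally. To see this, measure height orthogonally to the translation. A descending arc and its two neighbouring ascending arcs are graphs over the same interval of heights. The first is strictly convex and the others are strictly concave. Comparing endpoints shows that one of the ascending arcs crosses the descending one. This contradicts the hypothesis on $X$.

Hence $k>0$, and after a dilation of $z$ the data form an orbit in $\mathcal M$. ∎

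### 2.4 A pencil of one-forms

Consider a $P$-admissible surface, and put
$$\lambda=-\phi/f,\qquad\mathcal A=A-\lambda\,\mathrm{Id},\qquad m=\lambda-\mu|T|^2,$$
$$W_1=u_+u_-=f^2(\lambda^2-|T|^2),\qquad W_2=f^2\big((\lambda-\mu)^2+(1-\mu^2)\nu^2\big).$$
By Proposition 6, $\lambda$ is analytic and $\lambda>|T|$. So $m$, $W_1/f^2$, $W_2/f^2$ and $\kappa=W_2/W_1$ are positive and analytic. Define
$$\sigma=\frac12\log\frac{u_+}{u_-},\qquad\tau=t+\frac1{\sqrt{1-\mu^2}}\arg\Big(\lambda-\mu+i\sqrt{1-\mu^2}\,\nu\Big).$$
The principal argument is well defined, since $\lambda>1$ where $\nu=0$. For $(\alpha,\beta)\ne(0,0)$ set
$$\omega=\alpha\,d\sigma+\beta\kappa\,d\tau .$$

*Remark.* The Euclidean analogue of $(\sigma,\tau)$ is the point where the normal line meets $P$. There, $\omega\equiv0$ says that the surface is rotational about a line of $P$.

**Proposition 8.**

1. *If $\omega\not\equiv0$, its zeros are isolated and have negative index.*
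2. *Let $c$ be a simple closed curve of the intersection with $P$, along which $\operatorname{tr}\mathcal A\ne0$. Then every $\omega$ has at least two zeros on $c$, and does not vanish identically on $c$.*
3. *On a non rotational unduloid, $\omega$ is a nowhere zero multiple of $dx$ for all but one value of $[\alpha:\beta]$.*

*Proof.* Write $Y\wedge Y'=\langle JY,Y'\rangle$, and put
$$Y_1=JT,\qquad Y_2=(\phi+\mu f)T-\nu\nabla f,\qquad\text{so that}\quad Y_1\wedge Y_2=fm .$$
We have $\nabla u_\pm=-SK_\pm^\top\pm e^{\pm s}\cosh\rho\,JT$ and
$$W_2\nabla\tau=W_2T-(\phi+\mu f)\nabla(\nu f)+\nu f\nabla(\phi+\mu f).$$
Together with (1) and (2), these give
$$W_1\nabla\sigma=f\mathcal AY_1,\qquad W_2\nabla\tau=f\mathcal AY_2.\tag{10}$$

The first field in (10) is $\frac12(u_-\nabla u_+-u_+\nabla u_-)$, so it is divergence free. For the second, (1) and (2) give
$$\operatorname{div}(f\mathcal A)=\nu\big(\mu fST-(f+\mu\phi)T\big),$$
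$$\nabla_YY_2=\langle ST,Y\rangle\nabla f-\langle S\nabla f-\mu\nabla f,Y\rangle T+\nu f(\mu SY-Y).$$
We substitute these, using $|S|^2=\mu^{-2}-2\det S$ and $\det A=\det S+|T|^2-\mu\langle ST,T\rangle$. The result is
$$\operatorname{div}(W_2\nabla\tau)=-2\mu\nu f^2\det\mathcal A.\tag{11}$$

From (1) and (2) we also get
$$f\nabla\lambda=\mathcal A\nabla f+\nu(1-\mu\lambda)fT,\qquad\nabla\nu=-\mathcal AT-mT.\tag{12}$$
The derivation $\nu(1-\mu\lambda)\partial_\lambda-m\,\partial_\nu$ multiplies both $W_1/f^2$ and $W_2/f^2$ by $-2\mu\nu$. So it kills $\kappa=\kappa(\lambda,\nu)$, and therefore
$$f\nabla\kappa=\mathcal AY_3,\qquad Y_3=\kappa_\lambda\nabla f-\kappa_\nu fT .$$
On $P$ both $Y_2$ and $Y_3$ are multiples of $\nabla f$, so $Y_3\wedge Y_2=O(|f|)$.

By (10), $\nabla\sigma\wedge\nabla\tau$ is a positive analytic multiple of $\det\mathcal A/f$. It is locally $O(|\omega|)$, because
$$\omega\wedge(\alpha\kappa\,d\tau-\beta\,d\sigma)=(\alpha^2+\beta^2)\,\kappa\,d\sigma\wedge d\tau .$$
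Since $d\omega=\beta\,d\kappa\wedge d\tau$, we conclude that locally
$$|d\omega|\le C|\omega|,\qquad|\operatorname{div}(W_1\omega)|\le C|f|^3|\omega|.\tag{13}$$

Take a zero of $\omega$, of order $j\ge1$, and a conformal parameter centred there. By (13), the leading part of $\omega$ is $dH$ for a homogeneous polynomial $H$ of degree $j+1$.

- If the zero is not on $P$, then $H$ is harmonic.
- If it is on $P$, choose the parameter so that $P$ corresponds to $y=0$. Then $\operatorname{div}(y^2\nabla H)=0$, so $yH$ is harmonic and $H=c\,y^{-1}\operatorname{Im}z^{j+2}$.

In both cases $H$ is a product of $j+1$ distinct real linear factors. So the zero is isolated and has index $-j$. This proves item 1.

For item 2, put $u_0=\langle N,\partial_s\rangle$. Along $c$, the vector $e=\nu\partial_s-u_0\partial_t$ is a unit tangent, $Y_1=-u_0\partial_\rho$ and $Y_2=-\nu\partial_\rho$. Hence
$$\nu Y_1-u_0Y_2=fY_0$$
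for an analytic field $Y_0$. Since $Y_0\wedge Y_1=u_0m$ and $Y_0\wedge Y_2=\nu m$, the field $Y_0$ is not parallel to $\partial_\rho$ along $c$.

By (12), $\mathcal A\partial_\rho=0$ along $c$. As $\operatorname{tr}\mathcal A\ne0$, the vector $\mathcal AY_0$ is a nonzero multiple of $e$. By (10),
$$\nu\,d\sigma(e)-u_0\,\kappa\,d\tau(e)\ne0 .$$
So the plane vector $(d\sigma(e),\kappa\,d\tau(e))$ is never orthogonal to the tangent of $c$. It therefore has degree $\pm1$, and $\omega(e)$ takes both signs. Finally, $\omega(\partial_\rho)=0$ along $P$, since $\sigma$ and $\tau$ are even under the reflection. This proves item 2.

On an unduloid, (3) and (5) give $\mathcal A=\operatorname{diag}((p-q)/R,\,0)$, $\langle Y_1,e_1\rangle=-b$ and $\langle Y_2,e_1\rangle=-bI_2/\Lambda$. Hence
$$\omega=\frac{b^2}{\mu\Lambda^2W_1}(\alpha\Lambda+\beta I_2)\,dx,$$
which proves item 3. ∎

The next result will provide the hypothesis of item 2.

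**Proposition 9.** *Let $D=1-\mu^2|T|^2$ and $G=\mu f\operatorname{tr}\mathcal A/D$. Where $\rho\ge0$,*
$$D\,\Delta G-4\mu^2\nu\langle A_0T,\nabla G\rangle\ge2\mu^2\nu^2|A_0|^2\,G .$$

*Proof.* Put $\tilde G=G+f=2(f+\mu\phi)/D$. We have $ST=A_0T+\frac D{2\mu}T$, and so
$$\nabla D=-2\mu^2\nu A_0T-\mu\nu DT,$$
$$\nabla(f+\mu\phi)=\tfrac D2\nabla f-\mu A_0\nabla f-\mu\nu(f+\mu\phi)T.$$
It follows that
$$\nabla G=-2\mu A_0Z,\qquad Z=(\nabla f-\mu\nu\tilde G\,T)/D .$$
Since $\operatorname{div}A_0=0$, we get $\Delta G=-2\mu\langle A_0,\nabla Z\rangle$. Now
$$D\,\nabla Z=\nabla^2f-\mu\tilde G(\nu^2S-ST\otimes T)-\mu\nu\nabla\tilde G\otimes T-\nabla D\otimes Z .$$
In the product with $A_0$, the terms in $\langle A_0T,T\rangle$ and $\langle A_0T,\nabla f\rangle$ cancel. What remains is
$$D\,\Delta G-4\mu^2\nu\langle A_0T,\nabla G\rangle=2\mu|A_0|^2\Big(\mu\nu^2(G+f)+\frac{fm}D\Big).$$
The inequality follows because $f\ge0$ and $m>0$. ∎

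## 3. Classification results

We write $w\approx0$ when $w=O(e^{-\delta x})$ for some $\delta>0$. If all derivatives of $w$ are bounded, interpolation shows that they are then $\approx0$ as well.

**Theorem 2.** *Let $h>\frac12$ and let $E$ be an $h$-end in $\mathbb H^2\times\mathbb R$. There is a surface congruent to some $\mathcal D_{r,\theta}$ such that, outside a compact set, $E$ is a normal graph over one of its ends. The graph function and all its derivatives decay exponentially. In particular $E$ lies at bounded distance from a geodesic ray.*

*Proof.* In the first five steps we assume that $E$ is not confined, and we use the parametrization of Theorem 1.

*Step 1: the limits are unduloids.* For $x_n\to\infty$, compose $X(\cdot+x_n)$ with the translation which brings $X(x_n)$ to $s=t=0$. A subsequence converges smoothly to an immersed cylinder, which we call a *limit*. The set of limits is compact.

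By (8), $s\to+\infty$ along $E$. So the translates of the set $\mathcal K$ of Proposition 5 converge to the ideal point $s=-\infty$. On a limit, therefore, $\langle N,n\rangle\le0$ for every half-plane whose closure in the closed disc misses the closure of the geodesic $\rho=0$. By continuity the same holds for half-planes asymptotic to this geodesic. Their inner normals are positive multiples of $\operatorname{sign}(\rho)K_\pm$. So every limit is $P$-admissible, and by (8) Proposition 7 applies to it.

On $E$, the bounded holomorphic function $Q/dz^2$ converges exponentially to a constant, which must be $-k/4\mu$ with $k>0$. After a change of parameter $z\mapsto z+O(e^{-x})$ and a dilation, we may assume that $Q=-\frac1{4\mu}dz^2$ on a sub-end.

*Step 2: no limit is rotational.* The number $\mathcal W=\mathcal W(u_-,u_+)$ is unchanged by translations. So it is the same on $E$ and on all limits. Suppose that one limit is rotational. Then $u_+$ and $u_-$ are proportional on it, so $\mathcal W=0$. Also $F(\partial_s)=0$, by a mirror symmetry.

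On any limit, $\sigma$ changes by a constant over a period. Integration by parts shows that $\int W_1|\nabla\sigma|^2$ over a period is a multiple of $\mathcal W$. So $\sigma$ is constant, and all limits are rotational.

We now use a flux comparison of the kind found in [KKMS] and [Ma]. Far out, the horizontal sections of $E$ are simple curves smoothly close to circles. On each of them $\rho$ has exactly two critical points, both nondegenerate. So $E$ consists of two graphs $s=s_\pm(\rho,t)$ glued along folds.

Let $\iota$ be the smooth involution exchanging the two graphs. Let $\Gamma$ be a high regular level of the proper function $s+s\circ\iota$. It is homologous to $\partial E$.

The second term of $F(\partial_s)$ on $\Gamma$ is $\pm2h\int_\Gamma\sinh\rho\,dt$. It vanishes, because $\iota$ preserves $\rho$ and $t$ and reverses $\Gamma$. The first term is the integral, over the projection of $\Gamma$ to the $(\rho,t)$-plane, of
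$$\Big\langle\mathcal G(\nabla s_+)+\mathcal G(\nabla s_-),\frac{\nabla s_++\nabla s_-}{|\nabla s_++\nabla s_-|}\Big\rangle,\qquad\mathcal G(v)=\frac{\cosh^2\!\rho\;v}{\sqrt{1+\cosh^2\!\rho\,|v|^2}} .$$
This is positive, since $\mathcal G$ is odd and strictly monotone. So $F(\partial_s)\ne0$, a contradiction. We have also shown that $\mathcal W\ne0$.

*Step 3: $E$ is almost symmetric.* No limit has $s$ bounded, since $u_+$ would then contradict item 2 of Proposition 7. By (8) and compactness, there is $n$ such that $s(x+n,0)\ge s(x,0)+1$ for all large $x$. Hence $e^{-s}\approx0$.

The function $e^s\tanh\rho$ is the horizontal coordinate in the upper half-plane with $\xi=\infty$, and $K_-$ is its coordinate field. By Proposition 5, $\pm u_-\le0$ where $\pm e^s\tanh\rho\ge C$.

By Step 1, $E$ is uniformly transverse to $P$ far out. It meets $P$ in finitely many curves $y=y_j(x)$, with $y_j'\to0$. The function $e^su_-$ has bounded gradient and changes sign within distance $Ce^{-s}$ of each point of these curves. Therefore $\langle N,\partial_\rho\rangle\approx0$ along them.

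Let $e$ be the unit tangent of such a curve. Since $P$ is totally geodesic, it follows that $\langle Se,Je\rangle$, $\langle T,Je\rangle$ and the geodesic curvature of the curve in $E$ are all $\approx0$. So $\langle Ae,Je\rangle\approx0$, which gives $y_j'\approx0$. Thus each $y_j$ converges exponentially to a constant $\bar y_j$. On the lines $y=\bar y_j$ we obtain
$$\rho\approx0,\qquad\langle N,\partial_\rho\rangle\approx0,\qquad b\approx0,\qquad R_y\approx0,\qquad V\approx0 .$$

*Step 4: $V\approx0$ everywhere.* Let $\bar V(x_0)=\sup_{x\ge x_0}|V|$, and let $\delta$ be the decay rate of $V$ on the lines. We claim that for some $n$,
$$\bar V(x+n)\le\tfrac12\bar V(x)+ne^{-\delta x}\qquad\text{for all }x\ge n .$$
Otherwise the inequality fails at some $x_n\ge n$, for each $n$. Centre the function $V/\bar V(x_n)$ at a point beyond $x_n+n$ where its modulus exceeds $\frac12$. By Proposition 1, a subsequence converges to a nonzero bounded Jacobi function on a limit. This function vanishes on $\{\rho=0\}$, against Step 2 and Proposition 7. Iterating the claim gives $V\approx0$.

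*Step 5: convergence.* The map $\Phi$ takes values in a compact part of $\mathcal M$. By (4),
$$\Phi_x-\mathcal X(\Phi)\approx0,\qquad\Phi_y-\mathcal Y(\Phi)\approx0 .$$
So $I_1$ and $I_2$ converge exponentially to constants. The corresponding level is a compact orbit $\mathcal O$, hence an embedded torus or circle. Łojasiewicz's inequality for semialgebraic functions gives $\operatorname{dist}(\Phi,\mathcal O)\approx0$.

Project $\Phi$ to its nearest point on $\mathcal O$. The projection satisfies the same approximate equations. In linear coordinates on $\mathcal O$ the fields $\mathcal X,\mathcal Y$ are constant, so integration gives an exact solution $\Phi_0$ with $\Phi-\Phi_0\approx0$.

On the line $y=\bar y_1$ this solution has $b=0$. Place its immersion $X_0$ so that this line lies in $P$, with $e_2$ pointing to the same side as for $X$. Along the line, both immersions satisfy $t_x=Ra$ and $s_x\mp R\nu\approx0$, with the same sign. After a translation, their positions and frames differ there by terms $\approx0$.

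Integrating the frame equations over one period in $y$ gives $\operatorname{dist}(X,X_0)\approx0$, with all derivatives. So $E$ is a finitely sheeted normal graph over an end of the unduloid. Since $E$ is embedded and connected, there is only one sheet.

*Step 6: confined ends.* We may assume $t\to+\infty$. By (F3), $E$ is eventually a radial graph $\mathsf r(t,\vartheta)$ about the axis of a rotational unduloid $\mathcal D$. It remains to obtain a fixed translate of $\mathcal D$ and the rate.

Let $w_0$ be the normal component of the rotation about the axis. Let $w_1,w_2$ be those of two orthogonal horizontal translations through the axis. On $\mathcal D$ we have $w_0=0$ and $w_1+iw_2=\gamma e^{i\vartheta}$, where $\gamma$ is a periodic, nowhere zero function of the height. So all Wronskians of $w_0,w_1,w_2$ vanish on $E$. Moreover $\int w_i/|T|=0$ on each horizontal section, because Killing fields of $\mathbb H^2$ preserve area.

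Let
$$M_j=\min_{c\in\mathbb R^2}\ \sup_{j\le t\le j+2}|w_0-c_1w_1-c_2w_2|,$$
with minimizer $c^j$. Then $M_j\to0$, $c^j\to0$ and $|c^{j+1}-c^j|\le C(M_j+M_{j+1})$.

Suppose that $M_j$ does not decay exponentially. As in Step 4, there are $j_n\to\infty$ with $M_{j_n}>0$ and $M_j\le2M_{j_n}$ for $j\ge j_n-n$. Dividing the minimizing combinations by $M_{j_n}$, we obtain in the limit a Jacobi function $w$ on $\mathcal D$. It has at most linear growth, and it is not in the span of $w_1,w_2$.

In the conformal parameter $x+i\vartheta$, write the $l$-th Fourier coefficient of $w$ as $\gamma\zeta_l$. Then
$$(\gamma^2\zeta_l')'=(l^2-1)\gamma^2\zeta_l .$$
For $|l|\ge2$, nonzero solutions grow exponentially in some direction, so $\zeta_l=0$. For $|l|=1$, the vanishing Wronskians give $\zeta_l'=0$. For $l=0$, the vanishing means give $\zeta_0=0$. So $w$ is in the span of $w_1,w_2$, a contradiction.

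Thus $M_j$, $c^j$, $w_0$ and $\mathsf r_\vartheta$ decay exponentially. So $\mathsf r(t,0)$ solves the equation of rotational $h$-surfaces up to an exponentially small error. Its first integral, the vertical flux, converges exponentially. The limiting level is a periodic orbit or a nondegenerate centre, and the projection argument of Step 5 completes the proof. ∎

**Theorem 3.** *Let $h>\frac12$. A connected, properly embedded $h$-surface in $\mathbb H^2\times\mathbb R$ with finite genus and two ends is congruent to some $\mathcal D_{r,\theta}$. In particular its genus is zero.*

*Proof.* Let $\Sigma$ be the surface and $g$ its genus. If both ends are confined, the result is (F3). If exactly one were confined, then $\mathcal W(u_-,u_+)$ would be nonzero on the other end by Step 2, and zero on the confined end by Step 6. This is impossible, since the two ends carry homologous cycles. So neither end is confined. Let $\xi_1,\xi_2$ be their ideal points.

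*The mirror plane.* If $\xi_1,\xi_2\notin\partial_\infty\Pi$, then $\Sigma\cap\Pi$ is compact by Theorem 2. Alexandrov reflection gives $\langle N,n\rangle\le0$ on $\Sigma\cap\partial\Pi$.

If $\xi_1=\xi_2$, this holds by continuity for both sides of every geodesic ending at $\xi_1$. Then $\Sigma$ is invariant under a parabolic group, which contradicts Theorem 2. So $\xi_1\ne\xi_2$, and $\Sigma$ is $P$-admissible for the geodesic joining them. By Proposition 6 it is symmetric with respect to $P$. The proof of Theorem 2 shows that both ends converge to non rotational unduloids with the same mirror plane.

Since $\phi/f<0$, each half-line orthogonal to $P$ can cross $\Sigma$ only from the mean convex side to the other side. So $\Sigma\cap\{\rho>0\}$ is a graph over a connected domain $\Omega\subset P$. Outside a compact set, $\Omega$ consists of two half-strips, on which $s\to\pm\infty$. Hence $\Omega$ is a strip with $g$ holes, and $\Sigma\cap P$ consists of two noncompact curves and $g$ simple closed curves.

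*The sign of $\operatorname{tr}\mathcal A$.* On the limiting unduloids, $\operatorname{tr}\mathcal A=(p-q)/R<0$. So, on $\Sigma\cap\{\rho\ge0\}$, the function $G$ of Proposition 9 vanishes on the boundary, has $\limsup G\le0$ at infinity, and is not identically zero. The maximum principle and Hopf's lemma give $G/f<0$ up to the boundary. Thus $\operatorname{tr}\mathcal A<0$ along $\Sigma\cap P$.

*The index count.* Suppose that $g\ge1$. By Proposition 8, every form $\omega$ of the pencil has at least $2g$ zeros on the closed curves. Moreover all its zeros are isolated and have negative index.

Call $\omega$ exceptional if it vanishes on one of the two limiting unduloids. Up to scale there are at most two exceptional forms. Choose a point $o$ on a noncompact curve of $\Sigma\cap P$ which is not a zero of either of them. At $o$ all forms of the pencil vanish on $\partial_\rho$, so one of them vanishes at $o$. This form $\omega$ is not exceptional, and it has at least $2g+1$ zeros.

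By item 3 of Proposition 8, the vector field dual to $\omega$ is transverse to the circles $x=\text{const}$ far out on both ends. Cut $\Sigma$ along two such circles. The Poincaré–Hopf theorem gives
$$-2g=\sum\operatorname{index}(\omega)\le-(2g+1),$$
which is absurd.

So $g=0$, and $\Sigma$ is conformally a cylinder. By Theorem 1, it satisfies the hypotheses of Proposition 7 with $\ell=s$. Hence it is an unduloid. ∎

**Corollary.** *Let $\Sigma$ be a connected, properly embedded $h$-surface of finite topology, with $h>\frac12$. Then $\Sigma$ has bounded curvature and at most linear area growth, and it lies at bounded distance from finitely many geodesic rays. If it has at most two ends, it is a rotational sphere or some $\mathcal D_{r,\theta}$.*

*Proof.* The first statement is Theorem 2. The compact case is in [HH], the case of one end is excluded in [EGR], and the case of two ends is Theorem 3. ∎

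*Remark.* We do not treat surfaces of infinite genus. The assumption $h>\frac12$ is essential, as the ends of [CS] and [ENS] show.
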